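\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\NE}{\overline{\rm NE}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\KAut}{KAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
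\DeclareMathOperator{\mult}{mult}

\title[Real forms of threefolds]{Smooth complex projective threefolds have finitely many real forms up to deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the real forms of a smooth complex projective threefold fall into finitely many deformation classes. Hence their real loci have finitely many diffeomorphism types, although the number of real forms can be infinite. The same holds for the actions of any given finite group. We also prove that an infinitesimally rigid threefold has finitely many real forms up to isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. A real form of $X$ is a real variety whose complexification is isomorphic to $X$. Real forms correspond to conjugacy classes of antiholomorphic involutions of $X$, and the real locus is the fixed set of the involution. Two real forms are \emph{deformation equivalent} if they are joined by a finite chain of smooth real families over discs. Their involutions are then conjugate by a diffeomorphism.

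Lesieutre \cite{Le18a} found the first $X$ with infinitely many real forms. Dinh and Oguiso \cite{DO19} found surfaces with this property, and Dinh, Oguiso and Yu found rational examples in every dimension at least two \cite{DOY22,DOY23}. In dimension three there are examples of Kodaira dimension $-\infty$, $0$ and $1$; see the introduction of \cite{DOYZ26} for the present picture. These constructions distinguish real forms by conjugacy classes in $\Aut(X)$. They leave open the topological side of the finiteness problem: \emph{can one projective variety have infinitely many real forms that differ topologically, or at least up to deformation?} Either of the two finiteness properties discussed by Kharlamov \cite{Kh05}, individual finiteness and deformation finiteness, would exclude this.

For a surface, the Smith--Thom inequality leaves finitely many possibilities for the real locus. In dimension three it does not, as the lens spaces show. We answer the question for all threefolds.

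\begin{theorem}\label{Main}
Let $X$ be a smooth complex projective threefold.
\begin{enumerate}
\item The real forms of $X$ fall into finitely many deformation classes. In particular, their real loci have finitely many diffeomorphism types.
\item For every finite group $F$, the actions of $F$ on $X$ by holomorphic and antiholomorphic automorphisms fall into finitely many equivariant deformation classes.
\end{enumerate}
\end{theorem}

The reason is that every finite group of such automorphisms preserves a polarization whose degree is bounded in terms of $X$ alone (Theorem \ref{Bounded}). This also shows that a threefold with infinitely many real forms must have non-trivial infinitesimal deformations.

\begin{theorem}\label{Rigid}
A smooth complex projective threefold $X$ with $H^1(X,T_X)=0$ has finitely many real forms up to isomorphism.
\end{theorem}

The earlier general criteria assume that $\Aut(X)$ acts on the N\'eron--Severi group through a virtually solvable group, or that $X$ satisfies a form of the cone conjecture \cite{CF19,DGLOWY}. Deformation finiteness is known for varieties of general type \cite{Kh05} and for hyperk\"ahler manifolds \cite{DIK07}. None of these results applies to a threefold with infinitely many real forms.

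We replace the cone conjecture by the following structure theorem. Let $\KAut(X)$ be the group of holomorphic and antiholomorphic automorphisms of $X$. It acts on divisors by taking images. Let $\Gamma$ be its image in $\GL(N^1(X))$, and let $G$ be the Zariski closure of $\Gamma$, an algebraic group over $\Q$.

\begin{theorem}\label{Structure}
For every smooth complex projective threefold $X$, at least one of the following holds.
\begin{enumerate}
\item $\Gamma$ is virtually solvable.
\item There are an arithmetic subgroup $\Sigma$ of $G$ containing $\Gamma$ and an integral class $A$ such that $gA$ is ample for every $g\in\Sigma$.
\item There is a $\KAut(X)$-equivariant almost holomorphic fibration $X\dashrightarrow S$ onto a smooth projective surface on which $\KAut(X)$ acts biregularly.
\end{enumerate}
\end{theorem}

In (2), the elements of $\Sigma$ need not come from automorphisms, and $\Gamma$ may have infinite index in $\Sigma$. Our main tool is a criterion (Proposition \ref{Uniform}) that gives ampleness uniformly over an infinite set of symmetries of the cubic intersection form. It measures the failure of nefness by the excess of the volume over the cube.

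The starting point for Theorem \ref{Structure} is a nef eigenclass of square zero. This comes from Truong \cite{Tr14} and was exploited by Lesieutre \cite{Le18b}. The way we obtain a fibration from an infinite orbit of divisors (Lemma \ref{Walls}) follows the strategy of \cite{Le18b}. For Calabi--Yau threefolds, boundedness in terms of the cubic form and the second Chern class is studied in the recent preprints \cite{CY26}, which we do not use. Our arguments need dimension three, and we do not know whether Theorem \ref{Main} holds in higher dimension.

Section \ref{sect2} collects facts on positivity, and Section \ref{sect3} proves the ampleness criterion. Theorems \ref{Structure}, \ref{Main} and \ref{Rigid} are proved in Sections \ref{sect4}, \ref{sect5} and \ref{sect6}.

\section{Preliminaries}\label{sect2}

From now on $X$ is a smooth complex projective threefold, $K$ is its canonical class and $h$ is a very ample class. Put $N=N^1(X)_\R$, with lattice $N_\Z$ and dual space $N_1$. For $x,y\in N$ we regard $xy$ as an element of $N_1$, and we write
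$$Q_x(y,z)=xyz.$$
A class in $N_1$ is \emph{movable} if it is non-negative on all effective divisors.

Call a real symmetric bilinear form $Q$ \emph{hyperbolic} if it has at most one positive eigenvalue. By the Hodge index theorem, $Q_x$ is hyperbolic if $x$ is nef or is a prime divisor. It is also non-degenerate if $x$ is ample. We constantly use the following property of a hyperbolic form.
\begin{itemize}
\item[(H)] Let $u\notin\ker Q$ and $Q(u,u)\ge0$. If $Q(u,x)=0$, then $Q(x,x)\le0$. Equality forces $x\in\R u+\ker Q$, and even $x\in\ker Q$ if $Q(u,u)>0$.
\end{itemize}
When $Q$ has a positive eigenvalue, the set $\{x\mid Q(x,x)\ge0\}$ is the union of two opposite convex cones, its \emph{halves}. For $u,v,w$ in the same half,
\begin{equation}\label{triangle}
Q(u,v)\ge0,\qquad Q(u,u)Q(v,w)\le2Q(u,v)Q(u,w).
\end{equation}
For a prime divisor $E$, we denote a resolution by $\tilde E$. The class $xE$ vanishes if and only if $x$ is numerically trivial on $E$. Adjunction gives
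\begin{equation}\label{adj}
K_{\tilde E}\cdot L\le(K+E)EL\qquad\text{for $L$ nef.}
\end{equation}

We write $B=P+\Phi$ for the divisorial Zariski decomposition of a pseudo-effective class $B$, with negative part $\Phi$. For $B$ big, $\sigma_Z(B)$ is its asymptotic multiplicity along a subvariety $Z$ \cite[Chapter III]{Na04}. It is continuous in $B$ and does not increase when a nef class is added. If $C$ is a curve and $\sigma_C(B)=0$, then $B\cdot C\ge0$. By \cite{BFJ09}, the volume is of class $C^1$ on the big cone, with derivative $3\langle B^2\rangle$, where $\langle\,\cdot\,\rangle$ is the positive product. Put
$$\delta_L(B)=B^2L-\langle B^2\rangle L.$$

\begin{lemma}\label{defect}
If $B=P+\Phi$ is big, $L$ is nef and $C$ is an irreducible curve, then $\langle B^2\rangle L\le P^2L$ and
$$\delta_L(B)\ge BL\Phi+\sigma_C(P)^2\,(L\cdot C).$$
\end{lemma}

\begin{proof}
We have $\langle B^2\rangle=\langle P^2\rangle$ and $B^2L-P^2L=BL\Phi+PL\Phi\ge BL\Phi$. So it suffices to prove $\delta_L(P)\ge\sigma_C(P)^2(L\cdot C)$. Adding a small ample class, we may assume that $P$ is rational and that $|mP|$ has no fixed divisor for divisible $m$. Two general members of $|mP|$ meet in an effective cycle. Its moving part has $L$-degree $m^2\langle P^2\rangle L+o(m^2)$. Its fixed part contains $C$ with multiplicity at least $m^2\sigma_C(P)^2$.
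\end{proof}

\begin{lemma}\label{movable}
Let $C\in N_1$ be movable.
\begin{enumerate}
\item If $L$ is nef, $L^3=0$, $L^2\ne0$ and $L\cdot C=0$, then $C\in\R_{\ge0}L^2$.
\item If $\alpha\ne0$ is nef, $\alpha^2=0$ and $\alpha\cdot C=0$, then $u\cdot C=0$ for all $u\in N$ with $u\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $DL^2>0$, and write $D=A-A'$ with $A,A'$ ample. Siu's inequality \cite[Theorem 2.2.15]{La04} for $A+tL$ and $A'$ shows that $D+tL$ is big for $t\gg0$. Thus $DL^2>0$ implies $D\cdot C\ge0$, which proves (1).

(2) It suffices to show that $B_t=h+u+t\alpha$ is big for $t\gg0$, since we may then replace $u$ by any real multiple. Choose a smooth $H\in|h|$, and $s_0>0$ with $h+u+s_0h$ ample. The restriction sequences for $H$ give
$$(B_t+s_0h)^3-\vol(B_t)\le3\int_0^{s_0}\vol_H\big((B_t+sh)|_H\big)\,ds.$$
For large $t_0$ the class $B_{t_0}|_H$ has positive square and degree, so it is big. For $t\ge t_0$ and $s\ge0$, the negative part of $(B_t+sh)|_H$ is at most that of $B_{t_0}|_H$. So the integrand is $(B_t+sh)^2h+O(1)$. Hence $\vol(B_t)\ge B_t^3-O(1)=3t\,h^2\alpha+O(1)$.
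\end{proof}

\begin{lemma}\label{square}
Let $\alpha\ne0$ and $\alpha^2=0$. Then $\alpha h^2\ne0$. If $\alpha h^2>0$ and $\alpha hE\ge0$ for every prime divisor $E$, then $\alpha$ is nef.
\end{lemma}

\begin{proof}
Let $A_1,A_2$ be ample classes on a smooth modification of $X$. Property (H) for $Q_{A_1}$ gives $\alpha A_1A_2\ne0$. This proves the first assertion. If $\alpha h^2>0$, all these numbers are positive by connectedness, so $\alpha$ is pseudo-effective by \cite{BDPP13}. Write $\alpha=P+\Phi$. In
$$0=\alpha^2h=P^2h+P\Phi h+\alpha\Phi h$$
all three terms are non-negative, so they vanish. By (H) for $Q_h$, both $P$ and $\Phi$ are multiples of $\alpha$.

Suppose $\Phi\ne0$. Each component $E$ of $\Phi$ has $\alpha hE=0$, hence $\alpha E=0$ by (H) for $Q_E$. So the effective divisor $\Phi$ is numerically trivial on its support, and is nef. Suppose $\Phi=0$. Lemma \ref{defect} gives $\sigma_C(\alpha+\varepsilon h)^2\,(h\cdot C)\le(\alpha+\varepsilon h)^2h\to0$ as $\varepsilon\to0$. By monotonicity all these multiplicities vanish, so $\alpha$ is nef.
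\end{proof}

\begin{lemma}\label{MM}
Let $Y$ be a smooth projective variety of dimension $n$, and let $L$ be a real nef class with $L^n=0$ and $K_YL^{n-1}<0$. Then $Y$ is covered by a family of curves of $L$-degree zero.
\end{lemma}

\begin{proof}
Let $A$ be ample and $A_\varepsilon=L+\varepsilon A$. By \cite[Theorem 5]{MM86}, a general point lies on a rational curve $R$ with
$$A_\varepsilon\cdot R\le 2nA_\varepsilon^n/(-K_YA_\varepsilon^{n-1})=O(\varepsilon).$$
So $A\cdot R$ is bounded, only finitely many classes occur, and $L\cdot R=0$ for small $\varepsilon$.
\end{proof}

\section{A uniform ampleness criterion}\label{sect3}

\begin{proposition}\label{Uniform}
Let $\sG$ be a set of automorphisms of $N_\Z$ preserving the cubic form and $K$. Let $L\in N$ satisfy $L^2\ne0$, and let $\Omega\subset N$ be a non-empty open convex cone. Assume that for all $g\in\sG$ and $x\in\Omega$:
\begin{itemize}
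\item[(a)] $gL$ is nef, and $g(x+tL)$ is ample for $t\gg0$;
\item[(b)] $gx\cdot gL\cdot E\ge0$ for every prime divisor $E$.
\end{itemize}
Then there is $A\in N_\Z$ such that $gA$ is ample for all $g\in\sG$.
\end{proposition}

\begin{proof}
We may assume that $1\in\sG$. Replace $\Omega$ by the set of ample classes in $\Omega+\R_{\ge0}L$. This preserves (a) and (b), and now $x^3$, $x^2L$, $xL^2$ are positive on $\Omega$. Choose a norm on $N$ such that $|K|\le1$ and every open unit ball meets $N_\Z$, and give $N_1$ the dual norm. Let $\sB_r$ be the closed ball of radius $r$ about a point $D$, chosen so that $\sB_4\subset\Omega$.

Fix $g\in\sG$ and transport all geometric notions by $g^{-1}$. Thus ``$x$ is nef'' now means that $gx$ is nef, and similarly for volumes and classes of subvarieties. Intersection numbers, the lattice and $K$ are unchanged. The symbol $\lesssim$ denotes an inequality up to a constant independent of $g$.

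Let $\tau\ge0$ be minimal such that $\sB_1+\tau L$ consists of nef classes. It is finite by (a). It suffices to prove $\tau\lesssim1$: if $\tau_0$ is a uniform bound, any lattice point in the interior of $\sB_1+\tau_0L$ will do. So assume $\tau\ge1$.

\smallskip
\emph{Step 1. For $x\in\sB_4$, the class $x+tL$ is big for all $t\ge0$, and}
\begin{equation}\label{integral}
\delta_L(x+tL)\ge0,\qquad\int_0^\infty\delta_L(x+tL)\,dt\lesssim1.
\end{equation}
Put $d(t)=\vol(x+tL)-(x+tL)^3$. It vanishes for $t\gg0$. Where $x+tL$ is big, $d'(t)=-3\delta_L(x+tL)\le0$ by Lemma \ref{defect} and (b). On that interval $\vol(x+tL)\ge(x+tL)^3\ge x^3>0$, so the interval contains $[0,\infty)$.

It remains to bound $\vol(x)$. Write $x=P+\Phi$. The Khovanskii--Teissier inequality for positive products gives
$$\vol(x)\,PL^2\le(\langle x^2\rangle L)^2\le(P^2L)(x^2L).$$
By \eqref{triangle} for $Q_L$, and by (b),
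$$(P^2L)(xL^2)\le2(PL^2)(PxL)\le2(PL^2)(x^2L).$$
As $PL^2>0$, we obtain $\vol(x)\le2(x^2L)^2/(xL^2)\lesssim1$.

\smallskip
\emph{Step 2. A curve of definite multiplicity.}
Choose a lattice point $A_0+\tau L$ with $A_0$ in the interior of $\sB_1$. It is ample. By \cite{De96} there is an absolute integer $m\ge2$ such that
$$H=2K+m(A_0+\tau L)=H_0+m\tau L$$
is very ample. Here $H_0\in m\sB_2$.

There are $x_0\in\sB_1$ and an irreducible curve $C$ with $(x_0+\frac\tau2L)\cdot C<0$. Then $L\cdot C>0$ and $x_0\cdot C<0$. Put $T=|C|/(L\cdot C)$. We have
$$\tau\lesssim T,\qquad H\cdot C\lesssim|C|,$$
and it suffices to bound $T$. Choose $x_1\in\sB_3$ with $x_1\cdot C\le-2|C|$, so that $(x_1+TL)\cdot C\le-|C|$. For an integer $k\ge1$, choose $x\in\sB_4$ with $|x-x_1|<1/k$ such that $B=k(x+TL)$ is integral. We can fix $k$, independently of $g$, so that
$$M=K+B+4H\quad\text{satisfies}\quad M\cdot C<0.$$
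Let $\sJ$ be the asymptotic multiplier ideal of the big divisor $B$, and let $Z$ be its zero set. The sheaf $\sO_X(M)\otimes\sJ$ is globally generated \cite[Corollary 11.2.13]{La04}, so $C\subset Z$. Every subvariety $Z'\subset Z$ has $\sigma_{Z'}(B)\ge1$ \cite[Proposition 9.5.13]{La04}. Write $B_t=x+tL=P_t+\Phi_t$. For $T/2\le t\le T$ we get
\begin{equation}\label{sigma}
\sigma_{Z'}(B_t)\ge1/k\qquad(Z'\subset Z).
\end{equation}
In the same range, $cB_t-M$ and $cB_t-H$ lie in $\Omega$ for a constant $c$ independent of $g$. So by (b), for every prime divisor $E$,
\begin{equation}\label{compare}
MLE\lesssim B_tLE,\qquad HLE\lesssim B_tLE.
\end{equation}

\emph{Step 3. Suppose that no prime divisor in $Z$ contains $C$.}
Let $\Phi'_t$ be the part of $\Phi_t$ formed by the components containing $C$. A general section of $\sO_X(M)\otimes\sJ$ vanishes on $C$ and on no component of $\Phi'_t$. Hence
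$$ML\Phi'_t\ge\mult_C(\Phi_t)\,(L\cdot C).$$
Also $\sigma_C(P_t)+\mult_C(\Phi_t)\ge1/k$ by \eqref{sigma}. Lemma \ref{defect}, (b) and \eqref{compare} now give $L\cdot C\lesssim\delta_L(B_t)$ for $T/2\le t\le T$. By \eqref{integral},
$$|C|=T\,(L\cdot C)\lesssim1.$$
So the integral class $C$ lies in a finite set independent of $g$. Then the positive number $L\cdot C$ is bounded away from zero, and $T\lesssim1$.

\smallskip
\emph{Step 4. Suppose that $C\subset E\subset Z$ for a prime divisor $E$.}
Lemma \ref{defect} and \eqref{sigma} give $\delta_L(B_t)\ge B_tLE/k$. By \eqref{integral} and \eqref{compare},
\begin{equation}\label{smallE}
T\cdot HLE\lesssim1.
\end{equation}
By (b) we have $|uLE|\lesssim|u|\,HLE$ for all $u\in N$. Therefore
$$(K+H)HE=(K+H_0)H_0E+m\tau(K+H_0)LE+m\tau HLE\lesssim|E|+1.$$
A general member of $|H|$ cuts $E$ in an integral curve, so $(K+E+H)EH\ge-2$. Moreover $(E^2L)(H^2L)\le(HLE)^2$ and $H^2L\ge H_0^2L$, so $\tau E^2L\lesssim1$. Together these give
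$$-Q_{H_0}(E,E)\lesssim|E|+1,\qquad|Q_{H_0}(E,L)|\lesssim1.$$
The forms $Q_{H_0}$ lie in a compact family of non-degenerate hyperbolic forms that are positive on $L$. Hence $|E|^2\lesssim|E|+1$, and the class $E$ lies in a finite set independent of $g$. The linear form $LE$ is non-zero because $L\cdot C>0$. It is non-negative on $\Omega$, so $DLE>0$. Thus $1\lesssim DLE\lesssim HLE$, and \eqref{smallE} gives $T\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{Structure}}\label{sect4}

In this section $\Gamma$ is not virtually solvable. Let $G^0$ be the identity component of $G$, and let $G^+$ be that of the Lie group $G(\R)$. Put
$$\Gamma^+=\Gamma\cap G^+,\qquad\Sigma^+=G^+\cap\GL(N_\Z),\qquad\Sigma=\Gamma\Sigma^+.$$
Then $\Sigma$ is arithmetic, and every finite index subgroup of $\Gamma^+$ is Zariski dense in $G^0$. The group $G$ preserves the cubic form and $K$. To obtain alternative (2), it suffices to verify the hypotheses of Proposition \ref{Uniform} for $\sG=\Sigma^+$.

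\subsection{The subspace $V$}
If all eigenvalues in a subgroup of $\GL_n(\Z)$ have modulus one, then only finitely many characteristic polynomials occur, and the identity component of its Zariski closure is unipotent. Since $G^0$ is not solvable, some $f\in[\Gamma^+,\Gamma^+]$ therefore has spectral radius $\lambda>1$ on $N$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that its spectral radius on $N_1$ is at most $\lambda$. By the Perron--Frobenius theorem there is a nef class $\theta\ne0$ with $f\theta=\lambda\theta$.

As $\lambda^2>\lambda$, the product $xy$ vanishes on the sum of the generalized eigenspaces for the eigenvalues of modulus $\lambda$. By (H) for $Q_h$, this sum is $\R\theta$. So $\theta^2=0$, and $\lambda^{-n}f^n$ converges to a projection $x\mapsto\ell_f(x)\theta$ (compare \cite{Tr14}).

Let $V$ be the span of $\Theta=\R_{>0}\,G^+\theta$. Every $\alpha\in\Theta$ has $\alpha^2=0$ and $\alpha h^2>0$, and $Q_\alpha$ is hyperbolic. The nef classes $\Gamma^+\theta$ span $V$. Let $\sC\subset\sP$ be the interiors in $V$ of the convex cones generated by $\Gamma^+\theta$ and by $\Theta$. We note that
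\begin{equation}\label{noline}
V^*\text{ has no }G^+\text{-invariant line.}
\end{equation}
Indeed, $f$ would act trivially on such a line. The line would then annihilate $\theta$, hence $\Theta$. The same conclusion holds for finite index subgroups of $\Gamma^+$.

Call a subvariety \emph{$V$-trivial} if $V$ is numerically trivial on it, and put
$$\sF=\NE(X)\cap V^\perp.$$
Kleiman's criterion gives the following way to check hypothesis (a).
\begin{itemize}
\item[(A)] If $L$ is an interior point of the cone of nef classes in $V$, and $x$ is positive on $\sF\setminus\{0\}$, then $x+tL$ is ample for $t\gg0$.
\end{itemize}

\begin{lemma}\label{adjV}
If $\Theta$ consists of nef classes and $E$ is a prime divisor with $V^2E\ne0$, then $(K+E)EL\ge0$ for all $L\in\sP$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{adj}, $K_{\tilde E}\cdot g\theta<0$ for $g$ in a non-empty open subset of $G^+$. By Lemma \ref{MM} and the Hodge index theorem, each such $g\theta|_{\tilde E}$ is proportional to the class of a curve. There are countably many such classes, so the analytic map $g\mapsto g\theta|_{\tilde E}$ takes its values in one isotropic line. Thus $V^2E=0$.
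\end{proof}

\subsection{The case $V^3\ne0$}

\begin{proposition}\label{Big}
If $V^3\ne0$, then alternative {\rm(2)} holds.
\end{proposition}

\begin{proof}
Fix $L\in\sC$. It is nef and big. Let $Z$ be its null locus, which equals its augmented base locus \cite[Corollary 5.6]{ELMNP09}. It does not depend on $L\in\sC$, so it is $\Gamma^+$-invariant. Its one-dimensional components are $V$-trivial. A two-dimensional component $E$ has $V^2E=0$. By (H), the subspace $\{v\in V\mid vE=0\}$ has codimension at most one in $V$, so it is $V$ by \eqref{noline}. Hence $Z$ is $V$-trivial.

Let $W\supset V$ be the rational subspace of classes that are numerically trivial on $Z$. For small $w\in W$, the augmented base locus of $L+w$ lies in $Z$, so $L+w$ is nef. In particular $W$ annihilates $\sF$.

\smallskip
\emph{Step 1. $G^+$ acts trivially on $N/W$.}
Let $\gamma\in\Gamma^+$ preserve every component of $Z$. It preserves degrees on the one-dimensional components. Let $E$ be a two-dimensional one, and write $L=A+aE+\Psi$ with $A$ ample and $\Psi$ effective, not containing $E$. Since $\gamma L\cdot E=0$, we get $\gamma A\cdot Eh\le-aE^2h$. So the restrictions to $E$ of the translates of any ample class are bounded. Thus $\Gamma^+$ has bounded, hence finite, image in $\GL(N/W)$. The assertion follows by Zariski density.

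\smallskip
\emph{Step 2. There is a nef $\alpha_*\in\Theta$ with $\alpha_*E\ne0$ for all prime divisors $E\not\subset Z$.}
Let $\Lambda$ be the closure of $\Gamma^+[\theta]$ in the locally closed orbit $G^+[\theta]\subset\P(V)$. Its points are represented by nef classes. Let $V'$ be the span of a sufficiently small neighbourhood of $[\theta]$ in $\Lambda$. It is $f$-invariant. If $\gamma\in\Gamma^+$ and $\ell_f(\gamma\theta)\ne0$, then $f^n\gamma[\theta]\to[\theta]$, so $\gamma\theta\in V'$. These $\gamma$ are Zariski dense in $G^0$, so $V'=V$. Thus every proper linear subspace meets $\Lambda$ in a nowhere dense set. Now apply Baire's theorem to the countably many proper subspaces $\{v\mid vE=0\}$.

\smallskip
\emph{Step 3. If $\alpha\in\Theta$ and $x\alpha=0$, there is $y\in N$ with $(y-x)V=0$ and $y^2x=0$.}
The assertion is $G^+$-invariant, so we may take $\alpha=\alpha_*$. Let $Z_i$ be the two-dimensional components of $Z$. They are $Q_h$-orthogonal to $L$, so $Q_h$ is negative definite on their span. Choose $y=x+\sum c_iZ_i$ with $yhZ_i=0$ for all $i$. Then $y^2Z_i\le0$ by (H). For any other prime divisor $E$, property (H) for $Q_E$ and $u=\alpha_*$ gives $y^2E\le0$. So $-y^2$ is movable, and $y^2x=0$ by Lemma \ref{movable}(2).

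\smallskip
\emph{Step 4. $\Theta$ consists of nef classes.}
Otherwise, by Lemma \ref{square}, there is a prime divisor $E$ such that $\beta\mapsto\beta hE$ takes a negative value on $\Theta$. It takes a positive value somewhere on $\Gamma^+\theta$. So it vanishes at some $\alpha\in\Theta$, and then $\alpha E=0$ by (H). Take $y$ as in Step 3 for $x=E$. Then
$$Q_E(y,y)=0,\qquad Q_E(y,\beta)=E^2\beta\le0\quad(\beta\in\Theta).$$
The inequality is (H) for $Q_\beta$ and $u=\alpha$, since $\alpha\beta\ne0$ when $\beta\notin\R\alpha$. Each half of $Q_E$ contains a non-empty open subset of $\Theta$, and $y$ lies in one of the halves. So $E^2\beta=0$ on an open subset of $\Theta$, that is, $E^2V=0$.

By (H) for $Q_L$ and $u=\alpha$, there is $c\in\R$ such that $x=E-c\alpha$ satisfies $xL=0$. Note that $x^2=E^2$. For $L'\in\sC$, property (H) for $Q_{L'}$ and $u=L$ gives $xL'=0$, because $L^2L'>0$. Hence $\beta hE=c\,\beta h\alpha$ on $\Theta$. This does not change sign, a contradiction.

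\smallskip
\emph{Step 5.} Let $g\in\Sigma^+$. By Steps 1 and 4 and by (A), hypothesis (a) holds for all ample $x$.

For (b), we first show that $\ker Q_L$ is the rational subspace $\{x\mid xW=0\}$. If $xL=0$, then $x^2L'\le0$ for $L'\in W$ near $L$, by (H), with equality at $L$. So $x^2W=0$, and (H) gives $xW=0$.

Divisors in $Z$ impose no condition in (b). For any other prime divisor $E$, the integral class $E'=g^{-1}E$ satisfies $L^2E'>0$ and $Q_L(E'+K,E')\ge0$, by Lemma \ref{adjV}. As $Q_L(L,L)>0$, this gives $|E'|\lesssim L^2E'+1$ for a norm on $N/\ker Q_L$. The image of $N_\Z$ there is a lattice, so $L^2E'$ is bounded away from zero. Hence $|E'|\lesssim L^2E'$. So (b) holds on the cone over a neighbourhood of $h+aL$, for $a$ large.
\end{proof}

\subsection{The case $V^3=0$}
We assume $V^3=0$ for the rest of this section.

\begin{lemma}\label{Lorentz}
On any smooth projective threefold, let $V'$ be a space spanned by nef classes, with $V'^3=0$ and $V'^2\ne0$. Then $vv'=q(v,v')\zeta$ on $V'$, for a movable class $\zeta\ne0$ and a form $q$ of signature $(1,\dim V'-1)$.
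\end{lemma}

\begin{proof}
For $L$ interior to the nef cone of $V'$, property (H) for $Q_L$ and $u=L$ gives $LV'\subset\R L^2$. By symmetry, all these classes $L^2$ are proportional. The form $q$ is a positive multiple of $Q_h|_{V'}$.
\end{proof}

The lemma applies to $V$, as $\dim V\ge2$ by \eqref{noline}. We fix $\zeta$ and $q$. The group $G^+$ multiplies $\zeta$ by a character $\chi$ and acts conformally on $(V,q)$, and $\chi(f)=1$. By \eqref{noline} there is no invariant line in $V$, so invariant subspaces are non-degenerate. Given one, either it or its orthogonal complement is negative definite, and then the other contains $\theta$. So $V$ is irreducible, and $\dim V\ge3$. By \cite{DSO01}, the image of $G^+$ contains ${\rm SO}^+(q)$. Thus $\Theta$ is a half of the light cone and $\sP$ is a half of the positive cone.

The whole group $\Gamma$ preserves $V$. Indeed, for $V'=\gamma V$, statement \eqref{noline} gives $VV'^2=V'V^2=0$. So Lemma \ref{Lorentz} applies to $V+V'$. There $f$ is an isometry preserving $V'$ and its definite complement, so $\theta\in V'$ and $V=V'$.

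Put $N_0=\{x\mid xV=0\}$. For every ample $A$, the form $Q_A$ is negative definite on $N_0$. In particular $-x^2\in\sF$ for $x\in N_0$. Call a prime divisor $E$ \emph{vertical} if $\zeta E=0$, and \emph{horizontal} otherwise.

\begin{lemma}\label{vertical}
If $E$ is vertical, then $VE\subset\R\zeta$.
\end{lemma}

\begin{proof}
By (H) for $Q_E$, we can write $vE=\ell(v)\eta$ with $\ell\in V^*$. Suppose $VE\ne0$. Then the $\Gamma^+$-orbit of $E$ is infinite, by \eqref{noline}. Fix $L\in\sC$. The form $Q_L$ is negative semi-definite on $\zeta^\perp$, and distinct prime divisors pair non-negatively. So only finitely many vertical divisors have negative square for $Q_L$. Hence some translate $E'$ of $E$ has $0\ne LE'\in\R\zeta$, by (H). This gives $\eta\in\R\zeta$.
\end{proof}

\begin{lemma}\label{face}
The group $G^+$ fixes the class of every $V$-trivial curve and preserves every extremal ray of $\sF$. Consequently $[G^+,G^+]$ acts trivially on $\sF$ and preserves the definite form $Q_h|_{N_0}$.
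\end{lemma}

\begin{proof}
Let $M\subset N_1$ be spanned by the $V$-trivial curves, and let $L\in\sC$. Let $C\notin\R\zeta$ span an extremal ray of $\sF$. By Lemma \ref{movable}(1), $E\cdot C<0$ for some prime divisor $E$. By extremality, $C$ is the image of a pseudo-effective class on $\tilde E$. By Zariski decomposition, $C$ is then a multiple of an irreducible curve, or the image of a nef class on $\tilde E$. In the second case $E$ is $V$-trivial. Otherwise the Hodge index theorem would make $E$ vertical and $C$ proportional to $LE$, against Lemma \ref{vertical}. In both cases $C\in M$. So it suffices to show that $G^+$ acts trivially on $M$.

We claim that an element $\gamma\in\Gamma^+$ with $\chi(\gamma)\le1$ has spectral radius $\nu\le1$ on the span of $\sF$. Suppose $\nu>1$. Take an eigenvector in $\sF$ for $\nu$, and the smallest face containing it. On the span of this face, $\gamma/\nu$ generates a relatively compact group. Let $C$ be extremal in the face. Then $C\notin\R\zeta$, and $\nu^{-n_i}\gamma^{n_i}C\to C$ for some $n_i\to\infty$. With $E$ as above, $\gamma^{-n_i}E\cdot C\to-\infty$. So a second prime divisor $E'$ is negative on $C$. This excludes the nef case, so we may take $C$ to be an irreducible curve. Then infinitely many distinct curves $\gamma^{n_i}C$ lie in $E\cap E'$, which is absurd.

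The claim applies to $\gamma$ or to $\gamma^{-1}$, and $M$ is rational. So all eigenvalues of $\Gamma^+$ on $M$ have modulus one, and $G^0$ acts unipotently on $M$. Take a Levi decomposition $G^0=R\ltimes U$ over $\R$. Then $R$ acts trivially on $M$, and $U$ acts trivially on $V$. If $U$ is non-trivial on $M$, complete reducibility gives a real element $\xi\ne0$ of the Lie algebra of $U$ that is fixed by $R$.

For $L\in\sC$, the map $\xi$ induces a nilpotent skew endomorphism of $N/\ker Q_L$ that kills the isotropic vector $L$. Such a map has the form $x\mapsto Q_L(L,x)w-Q_L(w,x)L$ with $w\perp L$. So the linear form
$$L\longmapsto L(\xi x)^2/(\zeta x)^2\qquad(\zeta x\ne0)$$
does not depend on $x$, and it vanishes at $L\in\sC$ only if the induced map is zero. It is preserved by $R$ and $U$ up to scalars, so it is zero by \eqref{noline}. Thus $\xi N\subset N_0$.

For $A$ ample, put $x=e^{t\xi}A-A\in N_0$. Then
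$$0=(A+x)^3-A^3=3A^2x+2Ax^2+(A+x)x^2,$$
and $(A+x)x^2=A(e^{-t\xi}x)^2\le0$. Since $Q_A$ is negative definite on $N_0$, the class $x$ is bounded in $t$. It is polynomial in $t$, so $\xi A=0$ for all ample $A$. This contradicts $\xi\ne0$.
\end{proof}

\begin{lemma}\label{Walls}
If some vertical divisor $E$ is not $V$-trivial, then $X$ is covered by a family of $V$-trivial curves.
\end{lemma}

\begin{proof}
By Lemma \ref{vertical} there is $e\in V\setminus\{0\}$ with $E-e\in N_0$. Replacing $E$ by a translate, we may assume that $e$ is orthogonal to neither isotropic eigenline of $f$ in $V$. The divisors $E_n=f^nE$ are then distinct. By Lemma \ref{face}, for fixed $i$,
\begin{equation}\label{growth}
hE_iE_n=q(f^ie,f^ne)\,h\zeta+O(1)\longrightarrow\infty\qquad(n\to\infty).
\end{equation}
All components of $E_i\cap E_n$ are $V$-trivial, since $VE_iE_n=0$.

Suppose that $E$ contains only finitely many $V$-trivial curves. Their union $Z_n$ in $E_n$ has degree independent of $n$, by Lemma \ref{face}. Let $H\in|h|$ be very general. At the points of $Z_n\cap H$, the curve $E_n\cap H$ has in total at most $b$ branches, of multiplicity at most $b$, with $b$ independent of $n$. By \eqref{growth}, for large $n$ each of $E_0\cap H,\dots,E_b\cap H$ has a branch with very large intersection multiplicity with one of these branches. Two indices $i\ne j$ use the same branch. For plane branches, the intersection multiplicity divided by the product of the multiplicities satisfies $I(\beta_1,\beta_2)\ge\min(I(\beta_1,\beta_3),I(\beta_2,\beta_3))$ \cite{Pl85}. So $hE_iE_j$ would be arbitrarily large for some $i,j\le b$, which is absurd.

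Thus $\tilde E$ contains infinitely many curves orthogonal to a non-zero nef class. By the Hodge index theorem, all but finitely many of them are pairwise disjoint and numerically proportional. By \cite[Theorem 2.1]{To00}, they lie in the fibres of a morphism onto a curve. So $V$-trivial curves of one class cover $E$. Curves of the same class cover every $E_n$, and hence a family of them covers $X$.
\end{proof}

We now prepare for hypothesis (b). Fix $L\in\sP$ with $L^2=\zeta$, and put $\kappa=K\zeta$. The form $Q_L$ is hyperbolic, because $G^+$ is transitive on the rays of $\sP$. We have $K^2V=0$ by \eqref{noline}, so $K$ and $L$ are both $Q_L$-isotropic. For $E\in N$ put $r=\zeta E$. If $\kappa\ne0$, put also
$$y=KLE/\kappa,\qquad E^\circ=E-(r/\kappa)K-yL,\qquad\|E^\circ\|^2=-Q_L(E^\circ,E^\circ).$$
The class $E^\circ$ is $Q_L$-orthogonal to $K$ and $L$, so $\|E^\circ\|^2\ge0$, and
\begin{equation}\label{ry}
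E^2L=2ry-\|E^\circ\|^2,\qquad(K+E)EL=(2r+\kappa)y-\|E^\circ\|^2.
\end{equation}

\begin{lemma}\label{slope}
Let $\sE\subset N$ be a set of classes with $r>0$ and $(K+E)EL\ge0$. If $\kappa\ne0$, assume also that $y\ge0$ and $\|E^\circ\|^2\lesssim r(r+y)$ on $\sE$. Then there is a non-empty open convex cone $\Omega$ of classes positive on $\sF\setminus\{0\}$ such that $xLE\ge0$ for all $x\in\Omega$ and $E\in\sE$.
\end{lemma}

\begin{proof}
If $\kappa=0$, then $KV\subset\R\zeta$ by (H), so $KV=0$ by \eqref{noline}. Thus $E$ lies in the half of $Q_L$ that contains the ample cone, and we take $\Omega$ to be the ample cone. If $\kappa\ne0$, then for $x$ near $h$,
$$xLE=(x\zeta)y+O(r+\|E^\circ\|)\ge-ar$$
for a constant $a$. Take the cone over a small ball about $h+aL$.
\end{proof}

\begin{proposition}\label{NotCovered}
If $X$ is not covered by $V$-trivial curves, then alternative {\rm(2)} holds.
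\end{proposition}

\begin{proof}
By Lemma \ref{MM}, $\kappa\ge0$. By Lemma \ref{Walls}, vertical divisors are $V$-trivial. For horizontal $E$, the form $Q_E|_V$ is a positive multiple of $q$, so $\Theta$ lies in the half of $Q_E$ that contains $\theta$ and $h$. Hence $\Theta$ is nef by Lemma \ref{square}. By Lemma \ref{face} and (A), hypothesis (a) holds for all $g\in\Sigma^+$ and all $x$ positive on $\sF\setminus\{0\}$.

Let $\sE$ be the set of $G^+$-translates of classes of horizontal divisors. It remains to check the hypotheses of Lemma \ref{slope}. Lemma \ref{adjV} gives $(K+E)EL'\ge0$ for $E\in\sE$ and $L'\in\sP$. This suffices if $\kappa=0$.

Let $\kappa>0$, so that $\chi=1$. By \eqref{ry}, $KL'E\ge0$ for all $L'\in\sP$. So $y\ge0$, and $|KvE|\lesssim y$ on $\sE$ for each $v\in V$. Therefore
$$\sU=\big\{C\in N_1\ \big|\ (C\cdot E)^2\lesssim r(r+y)\text{ on }\sE\big\}$$
is a $G^+$-invariant subspace. We have an invariant decomposition
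$$N=V\oplus\R K\oplus N',\qquad N'=\{x\mid x\zeta=0,\ xKV=0\}.$$
The $Q_L$-orthogonal complement of $K$ and $L$ is $N'+\ker Q_L$. So the required bound on $\|E^\circ\|$ follows once we show that $N'V\subset\sU$.

By Levi's theorem, the Lie algebra of $G^+$ contains a subalgebra $\mathfrak s$ mapping isomorphically onto $\mathfrak{so}(q)$. It has no compact quotient, so it acts trivially on $N_0$ by Lemma \ref{face}. Take $\theta'\in\Theta\setminus\R\theta$. Grade $N$ by the eigenvalues of the element of $\mathfrak s$ that has weight $1$ on $\theta$, weight $-1$ on $\theta'$, and weight $0$ on their orthogonal complement $V_0$ in $V$.

The form $Q_\theta$ takes a positive value on the plane spanned by $\theta'$ and $K$, and $N'$ is orthogonal to this plane. Let $x\in N'$ have weight $j$. If $j\ne-\frac12$, then $\theta x^2=0$, so $\theta x=0$ by (H). Likewise $\theta'x=0$ if $j\ne\frac12$. Suppose $j\ne\pm\frac12$. The linear form $x^2$ is non-positive on $\sP$ by (H), and it vanishes at the interior point $\theta+\theta'$. So $x^2V=0$, and (H) gives $xV\subset\R\zeta$. As $xKV=0$, we get $x\in N_0$.

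Hence $N'$ is the sum of $N_0$ and of spaces of weights $\pm\frac12$. In particular, the weight $-1$ space of $N$ is $\R\theta'$, and the weight $1$ space of $N_1$ is $\R\,K\theta$.

Let $x\in N'$ have weight $\frac12$. Then $x\theta=0$ and $x^2\in\R\,K\theta$. For $v\in V_0$ and $E\in\sE$, both $x$ and $v$ are $Q_E$-orthogonal to $\theta$. By (H) and the Cauchy--Schwarz inequality,
$$(xvE)^2\le(x^2E)(v^2E)\lesssim yr.$$
So $xV_0\subset\sU$. The same argument applies in weight $-\frac12$. Choose $\xi\in\mathfrak s$ of weight $-1$ and $v\in V_0$ with $\xi v=\theta'$. Then $x\theta'=\xi(xv)-(\xi x)v\in\sU$. Thus $xV\subset\sU$, and by symmetry this also holds in weight $-\frac12$.
\end{proof}

The next proposition completes the proof of Theorem \ref{Structure}.

\begin{proposition}\label{Covered}
Suppose that $X$ is covered by $V$-trivial curves. Then there are smooth projective varieties $Y$ and $S$ with $\KAut(X)$-actions, and equivariant morphisms
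$$X\xleftarrow{\ \mu\ }Y\xrightarrow{\ \pi\ }S,$$
where $\mu$ is birational and $\pi$ is a fibration in curves. Moreover $\mu^*V\subset\pi^*N^1(S)_\R$, and a general fibre of $\pi$ avoids the exceptional locus of $\mu$.
\end{proposition}

\begin{proof}
Take a family $\pi':Y'\to S'$ of $V$-trivial curves with irreducible general member, where $Y'$ and $S'$ are smooth and projective, $\dim S'=2$, and $\mu':Y'\to X$ is generically finite. For every curve $D\subset S'$, the divisor $\mu'_*\pi'^*D$ has $\zeta$-degree zero. Indeed, this holds for general very ample $D$ by the Hodge index theorem, and then for all $D$ by linearity.

Let $p=\mu'(u)$ be very general, and let $C$ be any $V$-trivial curve through $p$. Its class is movable, so it is proportional to $\zeta$ by Lemma \ref{movable}(1). Thus $C$ lies in every vertical divisor that it meets. In particular it lies in $\mu'(\pi'^{-1}D)$ for every curve $D$ through $\pi'(u)$. As $\mu'$ is finite over a neighbourhood of $p$, the curve $C$ is the image of the fibre through $u$.

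So a very general point lies on exactly one $V$-trivial curve. These curves determine a single surface in the Chow variety, whose universal family is birational to $X$. It is preserved by $\KAut(X)$, because $V$ is. Functorial resolution gives $S$ and $Y$.

The space $\mu^*V+\pi^*N^1(S)_\R$ is spanned by nef classes that vanish on the fibres, so Lemma \ref{Lorentz} applies to it. An automorphism inducing $f$ acts on it isometrically and preserves $\pi^*N^1(S)_\R$, whose complement is definite. So this subspace contains $\mu^*\theta$, and hence $\mu^*V$. Finally, a $\mu$-exceptional divisor is annihilated by $(\mu^*V)^2$, so it cannot dominate $S$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{sect5}

We deduce Theorem \ref{Main} from the following stronger statement.

\begin{theorem}\label{Bounded}
For every smooth complex projective threefold $X$ there is an integer $d$ such that each finite subgroup of $\KAut(X)$ fixes the numerical class of a very ample divisor $H$ with $H^3\le d$.
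\end{theorem}

\begin{proof}[Proof that Theorem \ref{Bounded} implies Theorem \ref{Main}]
Part (1) is a case of (2). Given an action of $F$, the tensor product of the $F$-translates of $\sO_X(H)$ is very ample and carries a semilinear action of $F$. It embeds $X$ equivariantly in some $\P^n$, with degree at most $|F|^3d$ and $n\le|F|^3d+2$. In each dimension, $F$ has finitely many representations by linear and antilinear maps, up to isomorphism. For each of them, the smooth invariant threefolds of bounded degree form a semialgebraic subset of a finite union of Hilbert schemes. This set has finitely many connected components. Two points of one component are joined by a chain of real analytic arcs, which give equivariant deformations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bounded}]
Let $F$ denote the image of the finite subgroup in $\Gamma$. It suffices to find an $F$-invariant integral ample class $A_F$ for which $A_F^3$, $KA_F^2$ and $K^2A_F$ are bounded. Then we take $H=2K+mA_F$, as in \cite{De96}.

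Arithmetic groups have finitely many conjugacy classes of finite subgroups \cite[Chapter 4]{PR94}. So do virtually solvable subgroups of $\GL(N_\Z)$, which are virtually polycyclic \cite{Se83}. In cases (1) and (2) of Theorem \ref{Structure}, we can therefore write $F=gF_0g^{-1}$ with $F_0$ in a finite list and $gA$ ample, for a fixed integral class $A$. Here $g\in\Gamma$ in case (1), and $g\in\Sigma$ in case (2). Then
\begin{equation}\label{average}
A_F=\sum_{s\in F}sgA=g\sum_{s\in F_0}sA
\end{equation}
has the required properties.

It remains to treat the situation of Proposition \ref{Covered}. We regard $V$ also as a subspace of $N^1(S)_\R$. We take for $\zeta$ the class of a general fibre, so that $q$ is the intersection form of $S$ and $\kappa+2$ is twice the genus of a fibre. We replace $\Gamma$ by the image of $\KAut(X)$ in $\GL(N)\times\GL(N^1(S)_\R)$, and redefine $G$ and $\Sigma$ accordingly. The new $G^+$ maps onto the old one. So $\Sigma$ preserves $V$, $\sP$, $\zeta$ and, by Lemma \ref{face}, also $\sF$. By \eqref{noline}, $V$ is orthogonal to $K_S$ and to every curve of $S$ with finite orbit.

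\smallskip
\emph{Step 1. Sections.}
If $\kappa=-2$, call a prime divisor $E$ with $\zeta E=1$ a \emph{section}. Suppose that there is one. Let $S_0\subset S$ be the invariant open set over which the fibres of $\pi$ are smooth and avoid the exceptional locus of $\mu$. Over $S_0$, the variety $Y$ is the bundle of lines in a vector bundle $\mathcal V$ of rank two, which we extend to $S$. A section $E$ corresponds to a saturated invertible subsheaf $\mathcal M\subset\mathcal V$. Put $e=\frac12c_1(\mathcal V)-c_1(\mathcal M)$. Since $c_2(\mathcal V\otimes\mathcal M^{-1})\ge0$,
$$e^2\ge\tfrac14c_1(\mathcal V)^2-c_2(\mathcal V).$$
For two sections $E,E'$, possibly equal, and $v\in V$, we have
\begin{equation}\label{sections}
EE'v=(e+e')\cdot v.
\end{equation}
This is immediate on $\P(\mathcal V)$. It holds on $X$ as well: on a common resolution, the two pull-backs of a section differ by divisors over $S\setminus S_0$, on which $v$ is numerically trivial.

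We have $e\cdot\theta\ge0$. Otherwise $E'=fE$ would satisfy $e'\cdot\theta=\lambda^{-1}e\cdot\theta$ by \eqref{sections}, so that $E'\ne E$ and $EE'\theta<0$. As $\KAut(X)$ permutes the sections, every $e$ is non-negative on $\Gamma\theta$.

\smallskip
\emph{Step 2. An arrangement of hyperplanes.}
For an irreducible curve $D\subset S$, adjunction gives $(D+\frac12K_S)^2\ge\frac14K_S^2-2$. So for some $c>0$, the $\Sigma$-invariant set
$$\sA=\{x\in\tfrac12N^1(S)_\Z\mid x^2\ge-c\}$$
contains all classes $D+\frac12K_S$ and all classes $e$. Let $\mathbb H=\{L\in\sP\mid q(L,L)=1\}$. The orthogonal complement of $V$ in $N^1(S)_\R$ is negative definite. Hence the hyperplanes $x^\perp\cap\mathbb H$, for $x\in\sA$ not orthogonal to $V$, form a locally finite family. A \emph{cell} is a maximal subset of $\mathbb H$ on which every $x\in\sA$ has constant sign, zero being allowed.

The image of $G$ in ${\rm O}(N^1(S))$ is a $\Q$-group. Its real points act properly on $V$, through a group containing ${\rm SO}^+(q)$. So its identity component has no non-trivial rational character. By the theorem of Borel and Harish-Chandra \cite[Chapter 4]{PR94}, $\Sigma$ acts on $\mathbb H$ through a lattice.

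The cusps of this lattice are fixed by parabolic isometries of $N^1(S)_\Z$, so they are represented by primitive integral isotropic vectors $u$. For small $\varepsilon$, the closed horoballs $\{p\mid p\cdot u\le\varepsilon\}$ are pairwise disjoint, and $\Sigma$ acts cocompactly on the complement $\mathbb H'$ of their interiors. If $x\in\sA$ vanishes at a point $p$ of such a horoball, the Cauchy--Schwarz inequality in $p^\perp$ gives $|x\cdot u|\le\sqrt c\,\varepsilon$. We take $\sqrt c\,\varepsilon<\frac12$, so that this forces $x\cdot u=0$.

\smallskip
\emph{Step 3. An invariant nef class.}
Averaging a point of $\sC$ gives an $F$-fixed point $p\in\mathbb H$ in the interior of the convex cone generated by $\Gamma\theta$. If $p\notin\mathbb H'$, then $F$ fixes the centre $u$ of the horoball containing $p$. In that case, move $p$ away from $u$ along a geodesic until it reaches $\mathbb H'$. It stays $F$-fixed, and by Step 2 it stays in its cell.

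So the cell of $p$ contains an $F$-fixed point $L_F\in\mathbb H'$. By cocompactness, the pairs formed by this cell and the image of $F$ in ${\rm O}(q)$ fall into finitely many $\Sigma$-orbits. We may therefore choose all the points $L_F$ in finitely many orbits $\Sigma L_1,\dots,\Sigma L_k$.

Each class $D+\frac12K_S$ or $e$ is either orthogonal to $V$ or positive at $p$, and in the second case it is positive at $L_F$. By local finiteness, $L_F$ is an interior point of the cone of nef classes in $V$. By \eqref{sections}, $E^2L_F\ge0$ for every section $E$.

\smallskip
\emph{Step 4. Conclusion.}
Fix $L=L_j$, and let $\sG$ be the set of $g\in\Sigma$ such that $gL=L_F$ for some $F$. We apply Proposition \ref{Uniform}. By (A), hypothesis (a) holds for all $x$ positive on $\sF\setminus\{0\}$. For such $x$, hypothesis (b) holds for vertical divisors, by Lemma \ref{vertical}.

Let $E$ be horizontal. Choose $\tilde E$ with a generically finite morphism to $S$. The ramification formula gives $K_{\tilde E}\cdot L_F\ge0$, since $K_S\cdot L_F=0$. By \eqref{adj}, the class $E'=g^{-1}E$ satisfies $(K+E')E'L\ge0$, and $r=\zeta E'$ is a positive integer.

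Suppose $\kappa\ne0$, and use \eqref{ry} for $E'$. If $2r+\kappa>0$, then $y\ge0$ and $\|E'^\circ\|^2\lesssim ry$. Otherwise $E$ is a section, so $\|E'^\circ\|=0$ and $2y=E^2L_F\ge0$. Thus Lemma \ref{slope} provides $\Omega$ for every value of $\kappa$. We obtain an integral class $A$ such that $gA$ is ample for all $g\in\sG$.

The stabilizer of $L$ in $\Sigma$ is arithmetic, being the pointwise stabilizer of the smallest rational subspace containing $L$. So it has finitely many conjugacy classes of finite subgroups. Hence each $F$ with $L_F\in\Sigma L$ can be written as $gF_0g^{-1}$, with $g\in\sG$ and $F_0$ in a finite list. Formula \eqref{average} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{Rigid}}\label{sect6}

Let $d$ be as in Theorem \ref{Bounded}. Let $\mathcal H$ be the scheme of finite type parametrizing smooth threefolds of degree at most $d$ in $\P^{d+2}$. For a very ample divisor $H$ on $X$ with $H^3\le d$, let $\mathcal H_H\subset\mathcal H$ be the set of threefolds isomorphic to $(X,[H])$ as numerically polarized varieties. It is non-empty and constructible. As $H^1(X,T_X)=0$, it is open in the classical topology, hence Zariski open.

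Distinct $\Aut(X)$-orbits of classes $[H]$ give disjoint open sets, so there are finitely many such orbits. By Theorem \ref{Bounded}, every antiholomorphic involution is therefore conjugate to one that fixes a class in a finite list. The stabilizer in $\Aut(X)$ of an ample class is an algebraic group. For any real structure on an algebraic group, the first Galois cohomology set is finite \cite[Section 2]{DGLOWY}. So each class in the list accounts for finitely many real forms. \qed

\end{document}
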